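\documentclass[aps,prb,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Complete integrability and exact spectrum of the long-range t-J models\\
with elliptic exchange and twisted boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Commuting constants of motion are known for the inverse-square supersymmetric
t-J model on a ring threaded by flux, and for its elliptic (Inozemtsev)
extension without flux. Neither set is known to distinguish the states, and the
completeness of the elliptic Bethe ansatz is open even for $SU(2)$. In this
letter we treat the elliptic $SU(m|n)$ chain for all $m$, $n$, lengths and
twists, zero twist included. We construct commuting charges and prove that their
joint eigenvalues, with multiplicities, are the solutions of one polynomial
equation. It equates a theta-function Wronskian with the matching polynomial of
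the exchange couplings. Outside a discrete set of values of the interaction
range, the charges separate all multiplets and a formula gives the energy of each
solution. In the inverse-square limit we obtain a complete set of charges, and
all levels in closed form, for every twist.
\end{abstract}
\maketitle

Exactly solvable chains are among the few strongly correlated systems that can be
followed at finite size without approximation. For isotropic nearest-neighbor
chains the theory is very complete. The conserved charges separate the
multiplets, and these correspond one to one to the solutions of a Wronskian form
of the Bethe equations (see Ref.~\cite{clv} and references therein). Much less is
known when the exchange has long range.

The best understood long-range models are the $1/r^2$ chain of Haldane and
Shastry \cite{hs} and its supersymmetric t-J version \cite{ky}. Their charges come
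from exchange operators \cite{pfm}, and their degeneracies from a Yangian
\cite{bghp}. Inozemtsev's elliptic exchange \cite{ino} joins them to the
nearest-neighbor models. For $SU(2)$ it has an extended Bethe ansatz
\cite{ino2}, whose completeness is proved for two magnons and open in general
\cite{kl}. For $SU(1|1)$ it describes free fermions \cite{fg}. Commuting charges
for the periodic elliptic chain of any rank were found in 2024 by Chalykh
\cite{chalykh}, who left the eigenvalues as a problem. We know of no solution of
the finite elliptic chain with more than two species.

A flux through the ring twists the boundary conditions. Fukui and Kawakami
introduced the twisted $1/r^2$ chain \cite{fk}. Liu and Wang \cite{lw} constructed
commuting charges for its $SU(m|n)$ version, but did not find their eigenvalues or
show that they separate the states. A recent study of the $SU(2)$ case finds
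levels missed by the equations of Ref.~\cite{fk}, and constructs part of the
spectrum \cite{kle}. With elliptic exchange, integrability has been studied for
the antiperiodic $SU(2)$ chain and for certain deformations \cite{sz,kl2}. In this
letter we take elliptic exchange, any $SU(m|n)$ and any twists, and prove four
statements. (A) The joint spectrum of a family of conserved charges is the
solution set of one polynomial equation. (B) This spectrum is simple outside a
discrete set of interaction ranges. (C) The energy of each simple solution is
given by a formula. (D) For the model of Liu and Wang there is a complete set of
charges for every twist, and all levels have a closed form.

Several ingredients are borrowed. We use the elliptic Dunkl operators of
Buchstaber, Felder and Veselov \cite{bfv}, and remove their poles by a variant of
the method of Refs.~\cite{efmv,chalykh}. The matrix $L$ below is Krichever's Lax
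matrix \cite{krichever}, and Eq.~(\ref{det}) is the form of its spectral curve
used in Ref.~\cite{dp}. Describing states by spaces of polynomials, and counting
them with a Wronski map, follows the work of Mukhin, Tarasov and Varchenko on the
Gaudin and nearest-neighbor models \cite{mtv,mtv2}. For those models the link with
classical particle systems is known as quantum-classical duality \cite{zabrodin}.

Consider $m$ bosonic and $n$ fermionic species on a ring of $N\ge2$ singly occupied
sites. The t-J model is the case $SU(1|2)$, with the hole as the boson. Species
$\nu$ has $N_\nu$ particles and twist $\phi_\nu\in[0,1)$. We number the particles
$a=1,\dots,N$ and write $\lambda_a$ for the twist of particle $a$. A wavefunction
$\psi(j_1,\dots,j_N)$ is a function on the $N!$ arrangements of the particles on
the sites $-\frac{N-1}2,\dots,\frac{N-1}2$. It is extended so that
$j_a\to j_a+N$ multiplies it by $e^{2\pi i\lambda_a}$. Physical wavefunctions are
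symmetric in each bosonic species and antisymmetric in each fermionic one. Let
$M_{ab}$ exchange $j_a$ and $j_b$, and abbreviate differences as
$j_{ab}=j_a-j_b$, $\lambda_{ab}=\lambda_a-\lambda_b$, and so on. The Hamiltonian is
\begin{equation}
H=-\sum_{a<b}J(j_{ab},\lambda_{ba})M_{ab},\qquad
J(d,\phi)=\sum_{l=-\infty}^{\infty}\frac{\kappa^2e^{2\pi il\phi}}{\sinh^2\kappa(d+lN)},
\label{ham}
\end{equation}
where $1/\kappa>0$ is the range. As $\kappa\to0$ this is the model of
Ref.~\cite{lw}, up to a gauge transformation and the sign convention for the flux.
As $\kappa\to\infty$ it becomes, after rescaling, the nearest-neighbor model. We
put $E_0=-\sum_{j<k}J(j-k,0)$.

Call the set of all particles with a given twist a cluster. Cluster $\alpha$ has
$N_\alpha$ members and twist $\phi_\alpha$. Permutations within clusters commute
with $H$, and their irreducible representations are labeled by $Y=(Y_\alpha)$,
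where $Y_\alpha$ is a Young diagram with $N_\alpha$ boxes. The \emph{sector} $Y$
is the multiplicity space of this representation among all wavefunctions. Its
dimension $D_Y$ is $N!$ divided by the product of all hook lengths of the
$Y_\alpha$. By Schur-Weyl duality the physical space is a sum of copies of
sectors, a vector in a sector standing for one multiplet of the unbroken symmetry.
If the species have different twists, each $Y_\alpha$ is a row (boson) or a column
(fermion), and a sector is just the space of states with given $N_\nu$.

Set $\eta=i\kappa/\pi$, $\tau=N\eta$ and $x_a=\eta j_a$. Let $\theta$ be the odd
theta function with $\theta'(0)=1$, $\theta(x+1)=-\theta(x)$ and
$\theta(x+\tau)=-e^{-i\pi\tau-2\pi ix}\theta(x)$, and define
\begin{equation}
\rho=\frac{\theta'}{\theta},\qquad V=-\rho',\qquad h=\frac{\theta''}{\theta},\qquad
\Phi(x,z)=\frac{\theta(x+z)}{\theta(x)\theta(z)} .
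\end{equation}
A tilde on these functions means that $\tau$ is replaced by $\eta$. Comparing poles
and multipliers gives $J(d,\phi)=(\kappa/\pi)^2\Phi'(\eta d,\phi)$, where the prime
acts on the first argument and $\Phi'(x,0)=-V(x)$. Thus $H=-(\kappa/\pi)^2K$ with
$K=\sum_{a<b}\Phi'(x_{ab},\lambda_{ba})M_{ab}$. We shall use the addition formula
\begin{equation}
\rho(x)\rho(y)+\rho(x-y)[\rho(x)-\rho(y)]=\tfrac12[h(x)+h(y)+h(x-y)-h(0)]
\label{add}
\end{equation}
and the Weierstrass three-term identity in the form
\begin{align}
\theta(x+\lambda+z)\theta(x'+\lambda')\Phi(x-x',\lambda'-\lambda)
={}&\theta(x'+\lambda+z)\theta(x+\lambda')\Phi(x-x',z)\nonumber\\
&-\theta(x+\lambda'+z)\theta(x'+\lambda)\Phi(\lambda-\lambda',z).
\label{three}
\end{align}

We begin by giving the $N$ particles distinct twists. The result quoted from
Ref.~\cite{bfv} is that, for unrestricted $x_a$ and any $\hbar$, the operators
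$\hat y_a=\hbar\,\partial/\partial x_a+\sum_{b\ne a}\Phi(x_{ab},\lambda_{ba})M_{ab}$
commute and satisfy
\begin{equation}
\sum_a\hat y_a^2=\hbar^2\nabla^2+2\hbar K+\sum_{a\ne b}[V(\lambda_{ab})-V(x_{ab})].
\end{equation}
On the ring we introduce an auxiliary site potential $w_j$ and put
\begin{equation}
y_a=w_{j_a}+\sum_{b\ne a}\Phi(x_{ab},\lambda_{ba})M_{ab}.
\end{equation}
These operators still commute, because $w_{j_a}+w_{j_b}$ commutes with $M_{ab}$.
They are Hermitian for real $w$. The physical case is $w=0$. There the term of
order $\hbar$ in $[\sum_b\hat y_b^2,\hat y_a]=0$ reads
$[K,y_a]=-\sum_{b\ne a}V'(x_{ab})$. This vanishes on the ring, since $V'$ is odd
and has period $\tau$. Hence $[H,y_a]=0$.

To find the joint eigenvalues $\mu_a$ of the $y_a$, introduce variables
$t_1,\dots,t_N$, with $\partial_a=\partial/\partial t_a$,
$\Delta=\prod_{a<b}\theta(t_{ab})$ and $S=\sum_a(t_a-\lambda_a)$. For any
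$\mu\in\mathbb C^N$ put $m_a=\sum_{b\ne a}\rho(\lambda_{ab})-\mu_a$, and define on
functions $F(t_1,\dots,t_N)$ the functional
\begin{equation}
\ell(F)=\frac1{\Delta}\prod_a(\partial_a-m_a)\,\Delta F\,\Big|_{t_a=\lambda_a}
=\sum_{\mathcal M}\prod_{\{a,b\}\in\mathcal M}V(\lambda_{ab})
\prod_{c\notin\mathcal M}(\mu_c+\partial_c)\,F\,\Big|_{t_a=\lambda_a}.
\label{ell}
\end{equation}
Here $\mathcal M$ runs over matchings, that is, sets of disjoint pairs, and
$c\notin\mathcal M$ means that $c$ is unpaired. The second form holds because
$\log\Delta$ is a sum of two-body terms with
$\partial_a\partial_b\log\Delta=V(t_{ab})$. In particular
$P_{\lambda,\mu}(u)=\ell(e^{uS})$ is a monic polynomial of degree $N$.

Let $\Pi(t)=\prod_a\theta(t-\lambda_a)$. Let $\Theta_z$ be the $N$-dimensional space
of entire functions $f$ such that $f/\Pi$ has period $1$ and is multiplied by
$e^{-2\pi iz}$ under $t\to t+\tau$. For any basis, $\det f_b(t_a)$ is a nonzero
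multiple of $\theta(z+S)\Delta$, as one sees from its zeros. For generic $z$ we may
take $f_b=\Pi(t)\Phi(t-\lambda_b,z)$. Then
$(u+\partial_t-m_a)f_b(\lambda_a)=\Pi'(\lambda_a)[u+\rho(z)+L]_{ab}$, where
$L=L_{\lambda,\mu}$ has entries $L_{aa}=\mu_a$ and $L_{ab}=\Phi(\lambda_{ab},z)$.
Taking determinants and comparing the coefficients of $u^N$, we get
\begin{equation}
\theta(z)\det[u+\rho(z)+L_{\lambda,\mu}]=\ell\big(e^{uS}\theta(z+S)\big)
=P_{\lambda,\mu}(u+\partial_z)\,\theta(z).
\label{det}
\end{equation}
So the characteristic polynomial of $L$ determines $P_{\lambda,\mu}$. Let $L^\circ$
and $P$ be the matrix and polynomial obtained on replacing the pairs
$(\lambda_a,\mu_a)$ by $(\eta j,w_j)$.

Now suppose $y_a\psi=\mu_a\psi$ for all $a$. With a free parameter $c$, form the
$N\times N$ matrix
\begin{equation}
v_{ja}=\sum_{j_a=j}\psi(j_1,\dots,j_N)\,\theta(x_a+\lambda_a+c+z)
\prod_{b\ne a}\theta(x_b+\lambda_b+c),
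\label{v}
\end{equation}
where the sum is over the arrangements with particle $a$ on site $j$. Insert
$y_a\psi$ in place of $\psi$ and apply Eq.~(\ref{three}) to each exchange term.
The result is
\[
\mu_av_{ja}=w_jv_{ja}+\sum_{k\ne j}\Phi(\eta j-\eta k,z)v_{ka}
-\sum_{b\ne a}\Phi(\lambda_{ab},z)v_{jb},
\]
or $L^\circ v=vL^T$. When the $w_j$ are far apart, there are $N!$ distinct joint
eigenvalues and each eigenvector is concentrated on one arrangement. Then $v$ is
invertible for generic $c,z$, and therefore
\begin{equation}
P_{\lambda,\mu}(u)=P(u).
\label{dual}
\end{equation}
The leading terms of these $N$ equations for $\mu$ are the elementary symmetric
functions, so they always have $N!$ solutions counted with multiplicity. It
follows by analytic continuation in $w$ that, for every $w$, these solutions are
the joint spectrum, and that $P_{\lambda,y}=P$ holds as an operator identity.
Identities of this kind are known \cite{km,chalykh2}. We have derived this one
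because $v$ will also give the energy.

Identical particles have equal twists, and there the $y_a$ have poles. Let
$\lambda^0$ be the physical twists and let $\lambda$ vary near $\lambda^0$. For $F$
holomorphic near $\lambda^0$ and symmetric within each cluster, define
\begin{equation}
T[F]=\sum_{\mathcal M}\prod_{\{a,b\}\in\mathcal M}V(\lambda_{ab})
\prod_{c\notin\mathcal M}(y_c+\partial_c)\,F\,\Big|_{t_a=\lambda_a}.
\label{charges}
\end{equation}
This operator is holomorphic at $\lambda^0$. To see it, consider a generic point of
a hyperplane $\lambda_a=\lambda_b$. There $y_a+y_b$, $\lambda_{ab}y_a$ and the other
$y_c$ are regular. So is $y_ay_b+V(\lambda_{ab})$, by the coefficient of $u^{N-2}$
in $P_{\lambda,y}=P$. Now Eq.~(\ref{charges}) has the form
$A_0+A_1y_a+A_2y_b+A_3[y_ay_b+V(\lambda_{ab})]$ with regular $A_i$, and $A_1-A_2$
is divisible by $\lambda_{ab}$ because $F$ is symmetric. So there is no pole on any
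of the hyperplanes.

Our charges are the values of $T[F]$ at $\lambda^0$. By continuity they commute with
each other, and at $w=0$ with $H$. They are Hermitian for real $F$ and $w$. A
permutation $\sigma$ within clusters conjugates $T[F]$ at $\lambda$ into $T[F]$ at
$\sigma\lambda$, so the charges act in each sector.

We next describe their joint eigenvalues, which we again call $\ell(F)$. For
distinct twists, the functional (\ref{ell}) depends only on the remainder of
$\Delta F$ after division by $\prod_{b\in\alpha}(t_a-\lambda_b)^2$ in each variable
$t_a$, $a\in\alpha$. On these remainders, which are antisymmetric within clusters,
it is a product of one-variable functionals. In the basis of monomials in
$t_a-\phi_\alpha$ this property is expressed by quadratic (Pl\"ucker and Segre)
relations, and these survive the limit. The limit is not zero, since
$\ell(e^{uS})=P(u)$. Hence every joint eigenvalue at $\lambda^0$ has the form
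\begin{equation}
\ell(F)=\frac1{\mathcal N}\prod_aQ_a(\partial_a)\,\Delta F\,\Big|_{t_a=\lambda_a^0}
\label{ellQ}
\end{equation}
with a constant $\mathcal N$ and polynomials $Q_a$. Only the span of the $Q_a$ in
each cluster matters. We make them unique by requiring that, within a cluster, they
are monic, have decreasing degrees, and none contains the leading power of another.

In the sector $Y$ the degrees in cluster $\alpha$ are
\begin{equation}
Y_{\alpha,i}+N_\alpha-i,\qquad i=1,\dots,N_\alpha,
\label{deg}
\end{equation}
where $Y_{\alpha,i}$ are the row lengths. Indeed, they have this form for some
diagrams $Z_\alpha$, of sizes as yet unknown. Take large integers $r_\alpha$ and
choose
\[
\Delta F=\prod_\alpha\Big\{\prod_{a<b\in\alpha}t_{ab}
\prod_{a\in\alpha}[1+g_\alpha(t_a-\phi_\alpha)]^{r_\alpha}\Big\}.
\]
Expand this in Schur functions by the dual Cauchy identity. Only diagrams contained
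in $Z_\alpha$ contribute to Eq.~(\ref{ellQ}). By the hook-content formula
\cite{macdonald}, $\ell(F)$ has degree $|Z_\alpha|$ in $g_\alpha$, with top
coefficient proportional to
$\prod_\alpha\prod_{\Box\in Z_\alpha}(r_\alpha-c_\Box)$. Here $c_\Box$ is the column
number of a box minus its row number.

On the other hand, put $\delta_a=\lambda_a-\phi_\alpha$ and expand as in
Eq.~(\ref{ell}), with $t_{ab}$ in place of $\theta(t_{ab})$. Apart from the factor
$\prod_a(1+g_\alpha\delta_a)^{r_\alpha-1}$ and a normalization with a nonzero limit,
$T[F]$ is a polynomial of degree at most $N_\alpha$ in $g_\alpha$. The coefficient
of $\prod_\alpha g_\alpha^{N_\alpha}$ is
\[
\prod_\alpha\ \sum_{\mathcal M\text{ in }\alpha}\ \prod_{\{a,b\}\in\mathcal M}
\frac{\delta_a\delta_b}{\delta_{ab}^2}\prod_{c\in\alpha,\ c\notin\mathcal M}
[r_\alpha+\delta_cy_c+O(\delta_c)].
\]
Let $\delta\to0$ with $\delta_b/\delta_c\to0$ for $b<c$ in each cluster. Then only
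the empty matching remains, and $-\delta_cy_c$ tends to the Jucys-Murphy element
$\sum_{b\in\alpha,\,b<c}M_{bc}$. The joint eigenvalues of these elements are the
contents $c_\Box$ of $Y_\alpha$ \cite{jucys}. The limit is therefore
$\prod_\alpha\prod_{\Box\in Y_\alpha}(r_\alpha-c_\Box)$. A diagram is determined by
its contents, so $Z_\alpha=Y_\alpha$.

The condition $\ell(e^{uS})=P(u)$ now reads, for $w=0$,
\begin{equation}
W(u)\equiv\frac1{\mathcal N}\prod_aQ_a(u+\partial_a)
\prod_{a<b}\theta(t_{ab})\Big|_{t_a=\lambda^0_a}
=\sum_{\mathcal M}u^{N-2|\mathcal M|}\prod_{\{j,k\}\in\mathcal M}
\Big[-\frac{\pi^2}{\kappa^2}J(j-k,0)\Big],
\label{main}
\end{equation}
where $\mathcal M$ now runs over matchings of the sites. We must show that every
solution occurs. Give $u$ weight one and the coefficient of $u^e$ in $Q_a$ weight
$\deg Q_a-e$. There are $N$ free coefficients, and their weights are the hook
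lengths of $Y$. The Taylor series of $\Delta$ at $\lambda^0$ starts with a product
of Vandermonde determinants. So the part of $W$ of top weight, which is $N$, is
proportional to the product over clusters of the ordinary Wronskians of the $Q_a$.
In particular, the constant $\mathcal N$ that makes $W$ monic does not depend on the
free coefficients.

The product of Wronskians is a multiple of $u^N$ only if all $Q_a$ are monomials,
as one sees by comparing degrees with orders of vanishing at $u=0$. By the weighted
B\'ezout theorem, $Q\mapsto W$ is then a finite map $\mathbb C^N\to\mathbb C^N$ of
degree $D_Y$.

Now let $w$ be complex, so that $P$ is an arbitrary monic polynomial. The joint
spectrum of the charges depends on $w$ only through $P$, since this is true for
distinct twists. By Eq.~(\ref{deg}) the same holds in each sector. Hence the
algebraic multiplicity of $Q$ as a joint eigenvalue in the sector $Y$, when $P=W$,
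is a well-defined function of $Q$. It is locally constant on the union of the
unramified fibers. That set is the complement of a hypersurface and is connected,
so the function is constant there. Its sum over a fiber of $D_Y$ points is the
dimension $D_Y$, so the constant is one. The other fibers follow by continuity, and
we have proved the first statement.

\medskip\noindent
(A) \emph{For every $\kappa>0$, all twists and every sector $Y$, the charges $T[F]$
at $w=0$ commute with $H$ and with each other. Their joint eigenvalues are given by
Eq.~(\ref{ellQ}), where $Q$ runs over all solutions of Eq.~(\ref{main}) with degrees
(\ref{deg}). The dimension of each joint eigenspace is the multiplicity of the
solution.}
\medskip

When the species have different twists, one polynomial per species suffices. Put
$\epsilon_\nu=1$ for bosons and $\epsilon_\nu=-1$ for fermions. Up to normalization,
the left side of Eq.~(\ref{main}) may then be replaced by
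\begin{equation}
\hat W(u)=\prod_\nu q_\nu(u+\epsilon_\nu\partial_\nu)
\prod_{\nu<\nu'}\theta(t_\nu-t_{\nu'})^{\epsilon_\nu\epsilon_{\nu'}}
\Big|_{t_\nu=\phi_\nu},
\label{super}
\end{equation}
with $q_\nu$ monic of degree $N_\nu$. For the t-J model there are three polynomials,
and they act on
$\theta(t_\uparrow-t_\downarrow)/[\theta(t_0-t_\uparrow)\theta(t_0-t_\downarrow)]$.

To prove this, note that $W(u+\partial_z)\theta(z)$ is a nonzero multiple of the
determinant of the linear system
\begin{equation}
Q_a(u+\partial_t)f(t)\big|_{t=\lambda^0_a}=0,\qquad a=1,\dots,N,\qquad f\in\Theta_z .
\label{lin}
\end{equation}
Put $g=e^{ut}f\prod_\nu\theta(t-\phi_\nu)^{\epsilon_\nu-N_\nu}$. For a row, the
conditions say that $g$ is regular at $\phi_\nu$ and that
$q_\nu(\partial_t)g$ vanishes there. For a column, they say that its polar part is a
multiple of $q_\nu(\partial_t)(t-\phi_\nu)^{-1}$. In both cases this defines $q_\nu$
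by an invertible triangular change of the free coefficients.

If $m=n$, the fermionic conditions make $e^{-ut}g$ a combination of the $n$
functions $q_\nu(u-\partial_\nu)\Phi(t-t_\nu,z')$ at $t_\nu=\phi_\nu$, where
$z'=z-\sum_\nu\epsilon_\nu\phi_\nu$. The bosonic conditions then give an $n\times n$
determinant. Frobenius' formula states that $\det\Phi(t_\nu-t_{\nu'},z')$, with
$\nu$ bosonic and $\nu'$ fermionic, is
$\pm\theta(z'+\sum_\nu\epsilon_\nu t_\nu)/\theta(z')$ times the theta product in
Eq.~(\ref{super}). So the determinant is a multiple of
$\hat W(u+\partial_z)\theta(z)$. This polynomial in $u$ has the same degree and
roots as $W(u+\partial_z)\theta(z)$, whose roots are generically simple. Hence
$\hat W\propto W$. If $m\ne n$, add empty species with new twists. They contribute
nonvanishing one-variable factors to Eq.~(\ref{super}), which another triangular
change absorbs into the $q_\nu$.

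We turn to the simplicity of the solutions, again for arbitrary twists. The charges
and both sides of Eq.~(\ref{main}) are holomorphic in $e^{-2\kappa}$ in the unit
disk. The description of the spectrum therefore extends to $\kappa=\infty$, where
$P=\prod_j(u+w_j)$ and
\begin{equation}
y_a=w_{j_a}+\pi\sum_{b\ne a}[\cot\pi\lambda_{ba}-i\,{\rm sgn}\,j_{ab}]M_{ab}.
\label{short}
\end{equation}
Here we can use the reality argument of Ref.~\cite{mtv2}. Let $\mathcal P$ exchange
the occupants of sites $j$ and $j+1$, and let
$\chi_a=\delta_{j_a,j+1}-\delta_{j_a,j}$. Then $\mathcal P\chi_a=-\chi_a\mathcal P$,
and $[\mathcal P,y_a]=2\pi i\chi_a$ when $w_j=w_{j+1}$. So if
$w_{j+1}-w_j=2i\beta$, the operator $R=1-(\beta/\pi)\mathcal P$ satisfies
$Ry_a=y_a'R$, where $y_a'$ has $w_j$ and $w_{j+1}$ interchanged.

For any real polynomial $P$ near $u^N$, place each complex conjugate pair of the
$w_j$ on adjacent sites. The product of the corresponding operators $R$ is positive
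and intertwines $y_a$ with $y_a^\dagger$. Therefore $T[F]$ has real eigenvalues for
real $F$, and all solutions of $W=P$ are real.

Reality forces simplicity, by a standard argument \cite{sottile}. Let $G$ be any
real polynomial of degree less than $N$. Through each solution of $W=u^N$ passes a
branch of solutions of $W=u^N+\varepsilon G$, given by a Puiseux series in
$\varepsilon$. It is real for both signs of $\varepsilon$, so it contains only
integer powers. Differentiating at $\varepsilon=0$ shows that $G$ lies in the range
of the Jacobian of $Q\mapsto W$. The Jacobian is thus invertible. The product of its
determinants over all solutions of Eq.~(\ref{main}) is holomorphic in
$e^{-2\kappa}$, and we have shown that it is nonzero at the origin.

\medskip\noindent
(B) \emph{Fix $N$ and the twists. Except for $\kappa$ in a set with no accumulation
point in $(0,\infty]$, Eq.~(\ref{main}) has $D_Y$ distinct solutions in every sector
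$Y$. The charges then generate a maximal commutative algebra on each sector, and
this algebra contains $H$.}
\medskip

We now come to the energy, and set $w=0$. Summing over $d$ and comparing poles, one
finds $\sum_{d=1}^{N-1}e^{2\pi idp}\Phi(\eta d,Np)=\tilde\rho(p)-\rho(Np)$, both
sides being odd with periods $1$ and $\eta$. So for $z=Np$ the plane wave
$e^{2\pi ijp}$ is a left eigenvector of $L^\circ$ with this eigenvalue. By
Eqs.~(\ref{det}) and (\ref{main}), the system (\ref{lin}) has a nonzero solution all
along the curve
\begin{equation}
u=-\tilde\rho(p),\qquad z=Np .
\label{curve}
\end{equation}
The zeros of this solution play the part of quasimomenta.

\medskip\noindent
(C) \emph{Let $Q$ be a simple solution of Eq.~(\ref{main}). On the curve
(\ref{curve}), the solutions of Eq.~(\ref{lin}) are the multiples of an entire
function $f(t,p)$ that does not vanish identically in $t$ for any $p$. Fix any $t$
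with $\Pi(t)\ne0$. Then $f(t,\cdot)$ has $N$ zeros $p_i$ modulo
$\mathbb Z+\eta\mathbb Z$. If $u_1,\dots,u_N$ are the roots of the polynomial
$\ell\big(e^{uS}\prod_a\theta(t-t_a)\big)$, the energy is}
\begin{equation}
E=2E_0+\frac{\kappa^2}{2\pi^2}\Big\{\sum_{i=1}^N\big[u_i^2-\tilde V(p_i)\big]
-\sum_{a=1}^Nh(t-\lambda^0_a)\Big\}.
\label{energy}
\end{equation}

We prove this by computing at generic $(\lambda,\kappa)$ and then taking a limit.
Let $\Omega(c)=\sum\psi\prod_a\theta(x_a+\lambda_a+c)$, summed over all arrangements.
The first step is to show that the functional $\psi\mapsto\Omega(\tau/2)$ is
generically cyclic for the $y_a$. Label arrangements by the permutations
$\sigma(a)=\frac{N+1}2-j_a$, and let $e_\sigma$ be evaluation at $\sigma$. As
$\kappa\to\infty$ our functional tends, after normalization, to
$\sum_\sigma e_\sigma$. If we also let ${\rm Im}\,\lambda_{ba}\to+\infty$ for all
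$b>a$, Eq.~(\ref{short}) gives
$e_\sigma y_a=-2\pi i\sum_b{\rm sgn}(b-a)\,e_{\sigma(ab)}$, summed over the
transpositions $(ab)$ that increase the length of $\sigma$.

The terms that increase the length by one are Monk's rule \cite{monk} for
multiplication by the degree-one classes in the cohomology of the flag manifold.
These classes generate the cohomology, so $\sum_\sigma e_\sigma$ is cyclic by
triangularity. Cyclicity is the nonvanishing of an analytic determinant, and so it
holds on a dense open set of real $(\lambda,\kappa)$. On that set the joint
eigenspaces of the $y_a$ are lines, and $\Omega\not\equiv0$ for each eigenvector
$\psi$.

Translation of all particles by one site commutes with the $y_a$, so it multiplies
$\psi$ by a phase $\zeta$. Consider $v_a=\sum_je^{2\pi ijp}v_{ja}$ at $z=Np$.
Shifting the sites in Eq.~(\ref{v}) shows that $c\to c+\eta$ multiplies $v_a$ by
$-\zeta^{-1}e^{-i\pi\eta-2\pi i(c+p)}$, while $c\to c+1$ multiplies it by $(-1)^N$.
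Entire functions of $c$ with these multipliers form a line, and $v_a=\Omega(c)$ at
$p=0$. Therefore
\[
v_a=\Omega(c+p)\,\hat v_a(p),\qquad \hat v_a(0)=1,\qquad \sum_a\hat v_a'(0)=0,
\]
with $\hat v_a$ entire. The last equality follows from
$\sum_a\partial_pv_a=N\Omega'$ at $p=0$. The relation $L^\circ v=vL^T$ gives
$L\hat v=[\tilde\rho(p)-\rho(Np)]\hat v$, whose expansion at $p=0$ gives
$\hat v_a'(0)=\mu_a+\sum_{b\ne a}\rho(\lambda_{ab})$. Define
\begin{equation}
f(t,p)=\tilde\theta(p)\,\Pi(t)\sum_b\hat v_b(p)\,\Phi(t-\lambda_b,Np).
\label{f}
\end{equation}
For integer $z$ the sum $\sum_bv_{jb}$ does not depend on $j$, so $\sum_b\hat v_b$
vanishes at $p=1/N,\dots,(N-1)/N$. Hence $f$ is entire. Its multipliers under
$p\to p+1$ and $p\to p+\eta$ are $(-1)^N$ and $-\zeta e^{-i\pi\tau-2\pi i(t+Np)}$,
and $f(t,0)=\Pi(t)$. It therefore has $N$ zeros $p_i$, and
$-\partial_p^2\log f|_{p=0}=\sum_i\tilde V(p_i)$.

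Let $K\psi=\mathcal E\psi$, and insert $K\psi$ in place of $\psi$ in $\Omega$. Use
$\Phi'(x,\lambda)=\Phi(x,\lambda)[\rho(x+\lambda)-\rho(x)]$, the limit $z\to0$ of
Eq.~(\ref{three}), and Eq.~(\ref{add}) twice. The term $(a,b)$ of $K$ is then found
to multiply the summand of $\Omega$ by
\[
\rho_a\rho_b-\tfrac12(h_a+h_b)+\rho(x_{ab})(\rho_a-\rho_b)
+\tfrac12h(\lambda_{ab})+\tfrac12h(x_{ab})-\rho(x_{ab})^2,
\]
where $\rho_a$ and $h_a$ are evaluated at $x_a+\lambda_a+c$. On the ring
$\sum_{b\ne a}\rho(x_{ab})=-2\pi ij_a$. Summing over pairs gives
\[
\mathcal E\,\Omega=\tfrac12\Omega''-\frac1{2N}\sum_a\partial_p^2v_a\big|_{p=0}
+\Big[\tfrac12\sum_{a<b}h(\lambda_{ab})+C\Big]\Omega .
\]
Here and below $C$ stands for a constant that depends only on $N$ and, continuously,
on $\kappa$. The terms with $\Omega''$ cancel, leaving
$\mathcal E=-\frac1{2N}\sum_a\hat v_a''(0)+\frac12\sum_{a<b}h(\lambda_{ab})+C$.
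Next expand Eq.~(\ref{f}). With $\rho_a$ and $h_a$ now evaluated at $t-\lambda_a$,
\[
\tfrac12\partial_p^2\log f\big|_{p=0}=\frac1{2N}\sum_a\hat v_a''(0)
+\sum_a\hat v_a'(0)\rho_a+\frac N2\sum_ah_a-\tfrac12\Big(\sum_a\rho_a\Big)^2+C .
\]
We eliminate $\hat v_a''(0)$ and insert the value of $\hat v_a'(0)$. The two-body
terms cancel by Eq.~(\ref{add}), and we obtain
\begin{equation}
\mathcal E=\tfrac12\sum_i\tilde V(p_i)
+\sum_a\big[\mu_a\rho(t-\lambda_a)-\tfrac12V(t-\lambda_a)\big]+C .
\label{calE}
\end{equation}
Put $\mathcal E_0=-(\pi/\kappa)^2E_0$. The coefficients of $u^{N-1}$ and $u^{N-2}$ in
Eqs.~(\ref{ell}) and (\ref{dual}) give
\begin{equation}
\sum_a\mu_a\rho(t-\lambda_a)=\mathcal E_0+\tfrac12\sum_a\rho(t-\lambda_a)^2
-\tfrac12\sum_iu_i^2 .
\label{mu}
\end{equation}

It remains to pass to the given $(\lambda^0,\kappa)$ and the given simple solution.
We must exclude that $f$ acquires spurious zeros in the limit. On the curve
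(\ref{curve}) define
\begin{equation}
B(t,s,p)=\tilde\theta(p)^N\,\ell\Big(e^{uS}\,\frac{\theta(z+t-s+S)}{\theta(t-s)}
\prod_a\frac{\theta(t-t_a)}{\theta(s-t_a)}\Big).
\end{equation}
This is an entire function of $p$, whose multipliers give it $2N$ zeros per cell.
At $p=0$ it equals $(-1)^N\Pi(t)/\Pi(s)$. Enlarge $\Theta_z$ by one function $g_s$
with a simple pole at $s$. For $\tilde\theta(p)\ne0$, $B$ is a nonzero multiple of
the determinant on this space of the $N$ conditions (\ref{lin}) and evaluation at
$t$.

For a simple solution, $B(\cdot,\cdot,p)$ never vanishes identically. First, the
system (\ref{lin}) has rank exactly $N-1$. Otherwise its determinant
$W(u+\partial_z)\theta(z)$ would be stationary in the coefficients of $Q$. This is
impossible, since it is a nonconstant affine function of the coefficients of $W$
and $Q\mapsto W$ is locally invertible. So $B$ is a nonzero multiple of the solution
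of Eq.~(\ref{lin}) at $t$, times $\mathcal D(g_s)$, where $\mathcal D\neq0$ is the
combination of the conditions that annihilates $\Theta_z$. By the Riemann-Roch
theorem, combinations of $\Theta_z$ and of the $g_s$ for many $s$ have arbitrary
Taylor coefficients at the $\phi_\alpha$ to any given order. Hence
$\mathcal D(g_s)\ne0$ for some $s$.

For generic parameters we can use the basis $\Pi(t)\Phi(t-\lambda_b,z)$,
$\Pi(t)\Phi(t-s,z)$. The determinant is that of $u+\rho(z)+L$, bordered by the row
$\Phi(t-\lambda_b,z)$ and the column $\Phi(\lambda_a-s,z)$. It factorizes through
the right and left null vectors. Now $L_{\lambda,\mu}^T=L_{-\lambda,\mu}$, and
Eq.~(\ref{dual}) is even in $\lambda$. So $\mu$ is also a joint eigenvalue for the
twists $-\lambda$, with its own function $f^*$ of the form (\ref{f}), and
\begin{equation}
\Pi(s)^2B(t,s,p)=\gamma(p)\,f(t,p)\,f^*(-s,p)
\label{fact}
\end{equation}
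for some meromorphic $\gamma$.

Choose generic parameters and eigenvectors whose $\mathcal E$ and $\ell$ converge to
those of the given state. Normalize $f$ and $f^*$ by their maxima on a fundamental
domain. Their multipliers stay bounded, so a subsequence has nonzero limits, and
Eq.~(\ref{fact}) persists with some $\gamma$. This $\gamma$ has as many poles as
zeros, because $2N=N+N$. It has no zeros, because $B(\cdot,\cdot,p)\not\equiv0$.
It therefore has no poles either. Consequently the limit of $f$ spans the solutions
of Eq.~(\ref{lin}) for every $p$, and $f(t,0)\ne0$. Equations (\ref{calE}) and
(\ref{mu}) thus pass to the limit.

Finally we fix $C$ with the symmetric state at zero twist. It is simple, since
$D_Y=1$, and it has $\mathcal E=\mathcal E_0$. Equation (\ref{lin}) gives
$f=\theta(t)^{N-1}\theta(t+Np)$, so $\sum_i\tilde V(p_i)=N^2V(t)$. Also
$\sum_ay_a\rho(t-\lambda_a)\to-V(t)\sum_{a<b}M_{ab}$ as $\lambda\to0$. The terms with
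$V(t)$ cancel in Eq.~(\ref{calE}), so $C=\mathcal E_0$. With Eq.~(\ref{mu}) this
gives Eq.~(\ref{energy}), and (C) is proved.

The inverse-square model, $\kappa=0$, can be solved more explicitly. Order the
species so that the $\phi_\nu$ do not decrease, and number the particles species by
species. Remove the factor $\prod_ae^{2\pi i\lambda_aj_a/N}$ from $\psi$, and put
$\omega_a=e^{2\pi ij_a/N}$. For noninteger $\phi$, $(\kappa/\pi)\Phi(\eta d,\phi)$
tends to $-i\sum_le^{2\pi il\phi}/(d+lN)$. This sum and the limit of $J$ are
evaluated in Ref.~\cite{lw}. For $\lambda_1<\dots<\lambda_N$ they give
$(N\kappa/2\pi^2)y_a\to\xi_a$, where
\begin{equation}
\xi_a=\sum_{b>a}\frac{\omega_aM_{ab}}{\omega_a-\omega_b}
+\sum_{b<a}\frac{\omega_bM_{ab}}{\omega_a-\omega_b},\qquad
H=H_{\rm HS}-\frac{4\pi^2}{N^2}\sum_a\lambda_a\xi_a .
\label{hs}
\end{equation}
Here $H_{\rm HS}$ is the untwisted Hamiltonian and the $\xi_a$ are the operators of
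Ref.~\cite{bghp}. The second formula extends to equal twists by continuity; for
$SU(2)$ a relation of this type appears in Ref.~\cite{kle}. The $\xi_a$ are Hermitian
and commute with each other and with $H_{\rm HS}$.

Since $\kappa^2V(\lambda_{ab})\to0$, the limit of Eq.~(\ref{dual}) says that the
joint eigenvalues of the $\xi_a$ are the $N!$ orderings of one list of numbers. On the
constant function $\xi_a=\frac{N+1}2-a$, which identifies the list. So there is
exactly one joint eigenvector for each ordering $a_1,\dots,a_N$ of the particles,
with $\xi_{a_k}=\frac{N+1}2-k$.

The exchange $M=M_{a,a+1}$ satisfies $M\xi_a-\xi_{a+1}M=1$, and commutes with the
other $\xi_b$ and with $H_{\rm HS}$. Let $\xi_a-\xi_{a+1}$ have the value $d$ on a
normalized joint eigenvector $\psi$. Then
\begin{equation}
\psi'=(M-1/d)\,\psi
\label{swap}
\end{equation}
belongs to the ordering with $a$ and $a+1$ interchanged. It is orthogonal to $\psi$,
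so its squared norm is $1-1/d^2$.

Write $\Lambda_k=\lambda_{a_k}$, and let braces denote the fractional part. For
distinct twists the energy of $\psi$ is
\begin{equation}
E=E_0+\frac{2\pi^2}{N^2}\sum_{k=1}^{N-1}k(N-k)\,\{\Lambda_{k+1}-\Lambda_k\}.
\label{levels}
\end{equation}
To prove this, regard both sides as functions of the $\Lambda_k$ modulo $1$. By
Eq.~(\ref{hs}) and summation by parts, their difference is locally constant where
the $\Lambda_k$ are distinct. It does not jump when $\Lambda_k$ crosses $\Lambda_l$
with $|k-l|>1$, because then $\psi'\ne0$ has the same eigenvalue of $H_{\rm HS}$ as
$\psi$. The region where $\Lambda_k\ne\Lambda_{k+1}$ for all $k$ is connected, and
the difference vanishes for the constant function. Hence it vanishes everywhere.

To impose the statistics, let $\nu_k$ be the species of $a_k$. By Eq.~(\ref{swap}),
the span of the eigenvectors with a given word $\nu_1\dots\nu_N$ is invariant under
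permutations within species. Let $\chi\ne0$ be a physical vector in this span. If
$a$ and $a+1$ belong to species $\nu$, then
$\langle\chi,\psi'\rangle=(\epsilon_\nu-1/d)\langle\chi,\psi\rangle$, and the factor
is nonzero when $\epsilon_\nu d<0$. Repeating such interchanges, we find that $\chi$
overlaps the eigenvector whose labels increase along the word for each bosonic
species and decrease for each fermionic one. Each word therefore carries at most one
physical state. There are as many words as physical states, so each carries exactly
one, and it has the energy of that eigenvector.

\medskip\noindent
(D) \emph{At $\kappa=0$, for all twists, the operators $\prod_{a\in\nu}(u+\xi_a)$,
one for each species, commute with $H$ and with each other and have simple joint
spectrum on the physical space. The eigenstates are labeled by the $(m+n)^N$ words
$\nu_1\dots\nu_N$. Their energies are given by Eq.~(\ref{levels}), with the braces
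read as $\phi_{\nu_{k+1}}-\phi_{\nu_k}+1$ if $\nu_k>\nu_{k+1}$ or if
$\nu_k=\nu_{k+1}$ is fermionic, and as $\phi_{\nu_{k+1}}-\phi_{\nu_k}$ otherwise.}
\medskip

At zero twist such charges define the Yangian Gelfand-Tsetlin basis \cite{tu}, and
Eq.~(\ref{levels}) becomes the known vertex-model form of the Haldane-Shastry
spectrum \cite{bbh}. For $SU(2)$ with $N=6$ and relative twist $1/2$, the values of
$36(E-E_0)/\pi^2$ are the sums of sublists of $5,8,9,8,5$. These are the levels
displayed in Ref.~\cite{kle}.

In conclusion, the spectral problem of the elliptic $SU(m|n)$ chain, periodic or
twisted, reduces to the polynomial equation (\ref{main}), which has no missing and no
spurious solutions. Equation (\ref{energy}) gives the energies. For the inverse-square
model of Liu and Wang we have found charges that separate all states, and every
level. We have not shown that the exceptional set of $\kappa$ in (B) is empty. At such
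a value, if there is one, (A) still holds and the energies follow from
Eq.~(\ref{energy}) by continuity in $\kappa$. Closed formulas for the elliptic
eigenvectors also remain to be found.

\end{document}
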